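\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb,mathtools,mathrsfs,enumerate,hyperref}
\numberwithin{equation}{section}
\newtheorem*{maintheorem}{Theorem}
\newtheorem*{maincorollary}{Corollary}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\newcommand\ZZ{\mathbb Z}\newcommand\QQ{\mathbb Q}\newcommand\RR{\mathbb R}
\newcommand\CC{\mathbb C}\newcommand\FF{\mathbb F}\newcommand\BB{\mathbb B}
\newcommand\Af{\mathbb A_f}\newcommand\Qb{\overline{\mathbb Q}}
\newcommand\cA{\mathscr A}\newcommand\cG{\mathscr G}\newcommand\cH{\mathscr H}
\newcommand\cM{\mathscr M}\newcommand\cO{\mathscr O}\newcommand\cT{\mathscr T}
\newcommand\cX{\mathscr X}\newcommand\cZ{\mathscr Z}
\DeclareMathOperator{\CH}{CH}\DeclareMathOperator{\Griff}{Griff}
\DeclareMathOperator{\pic}{Pic}\DeclareMathOperator{\Sym}{Sym}
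\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Or}{O}\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\AJ}{AJ}

\begin{document}
\title{Griffiths groups of moduli of polarized K3 surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that, for a set of degrees of density one, the Griffiths group of codimension $10$ cycles on the moduli space of polarized K3 surfaces has infinite rank. The cycles are combinations of ball quotients and are defined over number fields. In these degrees the Chow ring over $\Qb$ is therefore not finitely generated, and the Noether--Lefschetz loci do not generate it, even modulo algebraic equivalence.
\end{abstract}
\maketitle

\section*{Introduction}

Let $\cM_d$ be the moduli stack of primitively polarized K3 surfaces of degree $d$ with at most rational double points, and let $M_d$ be its coarse space. Divisors on $M_d$ are governed by Noether--Lefschetz theory. The Noether--Lefschetz divisors span $\pic(M_d)\otimes\QQ$ \cite{BLMM}, the dimension of their span is known \cite{Bru}, and Di Lorenzo, Fringuelli and Vistoli proved that $\pic(\cM_d)$ and $\pic(M_d)$ are free abelian groups of finite rank \cite{DFV}.

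It is natural to ask how much of this survives in higher codimension. The Noether--Lefschetz loci generate the tautological subring of the rational Chow ring \cite{PY}, and this subring is finite-dimensional \cite{BR}. It accounts for the cohomology in low degrees \cite{BLMM,BL}, and for $d=2$ it is the whole Chow ring \cite{COP}. For large $d$ the variety $M_d$ is of general type \cite{GHS}, so by the theorem of Mumford and Ro\u{\i}tman its group of zero-cycles over $\CC$ is very large. That phenomenon, however, uses points with transcendental coordinates, and it disappears modulo algebraic equivalence.

Two versions of the question thus remain: one can look at cycles defined over $\Qb$, or at cycles modulo algebraic equivalence. In codimension one both give back the Picard group. We show that in higher codimension finiteness fails in both senses at once. Write $\Griff^r$ for the group of homologically trivial cycles of codimension $r$ modulo algebraic equivalence, tensored with $\QQ$.

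\begin{maintheorem}[Theorem \ref{thm:main}]
There is a constant $N_0$ with the following property. Suppose that the even integer $d$ has a prime factor $N\equiv1\pmod 3$ with $N\ge N_0$ and $d>20N^2$. Then
\[ \dim_\QQ\Griff^{10}(M_d)=\infty , \]
and the cycles defined over $\Qb$ already span a subspace of infinite dimension.
\end{maintheorem}

\begin{maincorollary}[Corollary \ref{cor:main}]
For a set of degrees $d$ of density one, the rational Chow ring of $\cM_{d,\Qb}$ is not finitely generated, and its tautological subring has infinite codimension, even modulo algebraic equivalence.
\end{maincorollary}

The cycles are combinations of quotients of the $9$-dimensional ball. They parametrize K3 surfaces with complex multiplication by $\QQ(\sqrt{-3})$, and they all lie in one Noether--Lefschetz divisor. We detect them on the boundary of that divisor, where they degenerate to Heegner cycles for the cusp form of weight $18$ and level one.

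The closest earlier results concern Kuga--Sato varieties, on which CM cycles span subgroups of infinite rank in the Griffiths group \cite{Sch,Bes,Lil}. Kuga--Sato varieties occur in the toroidal boundary of $M_d$, but cycles supported there vanish on $M_d$ itself. Unitary cycles on odd orthogonal Shimura varieties and their norm relations were studied by Cornut \cite{Cor}; see also \cite{Zha}. Our Proposition \ref{prop:norm} is a relation of the same kind. The idea of propagating nonvanishing by reducing a norm relation modulo $p$ is known in the study of twisted $L$-values; see for instance \cite{KN}.

The constant $N_0$ is effective but very large. We obtain nothing for degrees without a suitable prime factor, for example when $d/2$ is prime.

\subsection*{Structure of the paper}
In Section \ref{sec:cycles} we construct cycles $C_1$ and $C_\ell$ on an orthogonal modular variety of dimension $18$ and prove a norm relation between them. In Section \ref{sec:boundary} we define an Abel--Jacobi invariant $b$ by restriction to the boundary, and we compute $b(C_1)$. In Section \ref{sec:infinite} we deduce that the classes $b(C_\ell)$ span a space of infinite dimension. In Section \ref{sec:Md} we push the cycles forward to $M_d$ and show, by an inequality for holomorphic $17$-forms, that only finitely many of these dimensions can be lost.

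\subsection*{Assumptions}
Chow groups have rational coefficients, so those of $\cM_d$ and $M_d$ agree \cite{Vis}. We set $p=13$ and fix an isomorphism $\Qb_p\simeq\CC$. Galois cohomology is continuous. Like \cite{BLMM}, we rely on Arthur's classification \cite{Art}; it enters only in Proposition \ref{prop:even}, through \cite{Tai}.

\section{Some cycles on a modular variety of dimension 18}\label{sec:cycles}

\subsection{}
Let $E=\QQ(\sqrt{-3})$, with ring of integers $\cO$. The lattice $L_0=E_8(-1)^{\oplus2}$ has an isometry $\zeta$ with $\zeta^2+\zeta+1=0$. Let $I=\cO$, with $\zeta$ acting as a primitive cube root of unity, and set
\[ L=I\oplus L_0\oplus I^\vee, \]
where $I$ and $I^\vee$ are isotropic and dual to each other. This is the even unimodular lattice of signature $(2,18)$, and $\zeta$ acts on it by isometries.

Put $V=L\otimes\QQ$, $V_0=L_0\otimes\QQ$ and $G=\SO(V)$. We write $\Or(V)$ and $\Or(V_0)$ for the groups of rational isometries. The centralizer $H\subset G$ of $\zeta$ is a unitary group of signature $(1,9)$. Let $H^1$ be the kernel of the $E$-linear determinant $\det_E$ on $H$, and let $H_0$ be the centralizer of $\zeta$ in $\SO(V_0)$. Set
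\[ D=\{[\omega]\in\mathbb P(V_\CC) : (\omega,\omega)=0,\ (\omega,\bar\omega)>0\}. \]
The intersection of $D$ with one fixed eigenspace of $\zeta$ is a ball $\BB$ of dimension $9$.

\subsection{}
Let $N>13$ be a prime with $N\equiv1\pmod3$, and let $\nu\in\FF_N^*$ have order $3$. Let $w$ be a line in the $\nu$-eigenspace of $\zeta$ on $L_0/NL_0$. It is isotropic. We will choose $w$ in Lemma \ref{lem:separation}.

Let $\cX$ be the set of pairs $(L',w')$, where $L'\subset V$ is an even unimodular lattice and $w'\subset L'/NL'$ is an isotropic line. Then $\cX=G(\Af)/K$, where $K$ is the stabilizer of $(L,w)$. Define $\cX_0$ in the same way from $V_0$.

For a neat open subgroup $K'\subset K$ we have the Shimura variety
\[ \Sh_{K'}=G(\QQ)\backslash D\times G(\Af)/K', \]
with its canonical model \cite{Del}. Let $\cZ$ be the group of $\Or(V)$-invariant cycles of codimension $9$ on $D\times\cX$, with integer coefficients, that induce algebraic cycles defined over $\Qb$ on the varieties $\Sh_{K'}$.

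For an odd prime $\ell\neq N$, a \emph{Hecke operator at $\ell$} will mean an element of the spherical Hecke algebra that commutes with the full orthogonal group of $V\otimes\QQ_\ell$, as an operator on functions of self-dual lattices. Its Satake transform is a symmetric function of the $20$ eigenvalues of the Satake parameter. We use the same terminology for $V_0$. Hecke operators with integer coefficients act on $\cZ$.

\subsection{}\label{ss:Z}
Let $\varphi\colon\cX\to\ZZ$ be invariant under $H^1(\Af)$ and supported on finitely many orbits. Define
\begin{equation}\label{eq:Z}
Z(\varphi)=\sum_{x\in\cX}\ \sum_{\gamma\in H^1(\QQ)\backslash \Or(V)}\varphi(\gamma x)\,[\gamma^{-1}\BB\times\{x\}].
\end{equation}
By strong approximation for $H^1$, this induces on $\Sh_{K'}$ a finite sum of images of connected components of unitary Shimura varieties. Hence $Z(\varphi)\in\cZ$. The group $H(\Af)$ acts on the functions $\varphi$ by translation, and the following hold.
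\begin{enumerate}[(a)]
\item $Z(T\varphi)=TZ(\varphi)$ for every integral Hecke operator $T$.
\item $Z(h\varphi)=Z(\varphi)$ for $h\in H(\QQ)$.
\item $Z(\varphi)$ is defined over $E^{\rm ab}$. The Artin symbol of $s\in\widehat\cO^*$, suitably normalized, takes it to $Z(h\varphi)$, where $h\in H(\Af)$ is any element with $\det_Eh=s/\bar s$.
\end{enumerate}
The first two follow from \eqref{eq:Z}. The third is the reciprocity law for the components of the Shimura varieties of $H$ \cite[\S2.6]{Del}. Recall that $\Gal(E^{\rm ab}/E)=\widehat\cO^*/\cO^*$.

Let $\varphi_1$ be the characteristic function of the $H^1(\Af)$-orbit of $(L,w)$, and set
\[ C_1=Z(\varphi_1). \]
For $s\in\widehat\cO^*$, the element $(s,1,\bar s^{-1})$ of $H(\Af)$ fixes $(L,w)$ and has determinant $s/\bar s$. So $\varphi_1$ is fixed by every element with such a determinant, and $C_1$ is defined over $E$.

\subsection{}
Let $\ell\ne N$ be a prime with $\ell\equiv1\pmod3$. Call a lattice $L'\subset V\otimes\QQ_\ell$ \emph{modular} if $L'^\vee=\ell^{-1}L'$. The self-dual lattices containing $L'$ correspond to the maximal isotropic subspaces of $L'^\vee/L'$, so they fall into two families. Two of them, $L_1$ and $L_2$, are in the same family exactly when the length $n(L_1,L_2)$ of $L_1/(L_1\cap L_2)$ is even. Define a Hecke operator by
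\[ (T_\ell\xi)(L_1)=\sum_{L'\subset L_1}\ \sum_{L_2\supset L'}(-1)^{n(L_1,L_2)}\xi(L_2), \]
where $L'$ is modular and $L_2$ is self-dual.

In the similitude group, $T_\ell$ is the difference of the two minuscule operators of half-spin type, composed with its transpose. The Satake transform of each of these two operators is $\ell^{45/2}$ times a half-spin character. The difference of the half-spin characters is $\prod_{i=1}^{10}(t_i^{1/2}-t_i^{-1/2})$. Therefore the Satake transform of $T_\ell$ is
\begin{equation}\label{eq:satake}
t\longmapsto\ell^{45}\det(1-t),\qquad t\in\SO_{20}(\CC).
\end{equation}

Let $E_\ell$ be the ring class field of $E$ of conductor $\ell$. It has degree $(\ell-1)/3$ over $E$, and it is totally ramified at the primes above $\ell$.

\begin{proposition}\label{prop:norm}
There is a cycle $C_\ell\in\cZ$ of the form \eqref{eq:Z}, defined over $E_\ell$, such that
\[ T_\ell C_1=3\Tr_{E_\ell/E}C_\ell . \]
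\end{proposition}

\begin{proof}
Write $V\otimes\QQ_\ell=V^+\oplus V^-$ for the eigenspace decomposition of $\zeta$. Then $H(\QQ_\ell)=\GL(V^+)$. The $\zeta$-stable self-dual lattices are the lattices $X\oplus X^\vee$ with $X$ a lattice in $V^+$. Let $\delta$ be the characteristic function of the set of all of them.

Write $\ell=\pi\bar\pi$ in $\cO$ and choose $h_0\in H(\QQ)$ with $\det_Eh_0=\pi/\bar\pi$. Its determinant $\varpi$ on $V^+$ has valuation $\pm1$. By \ref{ss:Z}, $h_0$ fixes the prime-to-$\ell$ factor $\varphi_1^\ell$ of $\varphi_1$. Set
\[ H'=\{h\in\GL(V^+):\det h\in\varpi^\ZZ(1+\ell\ZZ_\ell)\},\qquad H(\QQ_\ell)/H'\simeq\FF_\ell^*. \]
Let $\xi$ be an $H'$-invariant integer-valued function of self-dual lattices, supported on finitely many orbits. Define $Z'(\xi)$ by formula \eqref{eq:Z}, with $\varphi=\varphi_1^\ell\otimes\xi$ and with $H^1(\QQ)$ replaced by $H^1(\QQ)h_0^\ZZ$.

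The group $h_0^\ZZ$ permutes the $H^1(\QQ_\ell)$-orbits of lattices freely. So $\xi=\sum_nh_0^n\xi_0$ with $\xi_0$ supported on finitely many such orbits, and $Z'(\xi)=Z(\varphi_1^\ell\otimes\xi_0)$. In particular $Z'(\delta)=C_1$. By (c), an element $s\in\widehat\cO^*$ acts on $Z'(\xi)$ by translating $\xi$ by the class of $s/\bar s$ in $\FF_\ell^*$. Hence $Z'(\xi)$ is defined over $E_\ell$, whose Galois group over $E$ is $\FF_\ell^*/\mu_3$. It is now enough to find $\xi$ such that
\begin{equation}\label{eq:local}
T_\ell\delta=\sum_{h\in H(\QQ_\ell)/H'}h\xi .
\end{equation}

We have $(T_\ell\delta)(L_1)=\sum_{L'\subset L_1}a(L_1,L')$, where $a(L_1,L')$ is the signed number of $\zeta$-stable self-dual lattices containing $L'$. The function $a$ is invariant under $H(\QQ_\ell)$. Let $X_1$ be the projection of $L'$ to $V^+$, and let $X_2=L'^\vee\cap V^+$, so that $\ell X_2\subset X_1$. Then $X\oplus X^\vee$ contains $L'$ if and only if $X_1\subset X\subset X_2$. We may thus restrict to the $L'$ with $X_1\subset X_2$. Put $r(L')=\dim_{\FF_\ell}X_2/X_1$.

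If $r=r(L')>0$, then in terms of Gaussian binomial coefficients
\[ a(L_1,L')=\pm\sum_{j=0}^r(-1)^j\binom rj_{\!\ell}\equiv\pm\sum_{j=0}^r(-1)^j\binom rj=0\pmod{\ell-1}. \]

If $r(L')=0$, put $X=X_1=X_2$. The image of $L'$ in $X/\ell X\oplus X^\vee/\ell X^\vee$ is maximal isotropic, projects onto the first summand, and meets that summand trivially. So it is the graph of a nondegenerate alternating form on $X/\ell X$. An element of $\GL(V^+)$ that stabilizes $L'$ preserves $X$ and this form, hence lies in $H'$. Thus $H(\QQ_\ell)/H'$ acts freely on the set of $H'$-orbits of lattices with $r=0$. Choose an $H'$-stable set $\Omega$ of such lattices whose $\ell-1$ translates partition the set of all of them. Then
\[ \xi(L_1)=\frac1{\ell-1}\sum_{L'\subset L_1,\ r(L')>0}a(L_1,L')+\sum_{L'\subset L_1,\ L'\in\Omega}a(L_1,L') \]
is integer-valued and $H'$-invariant, and it satisfies \eqref{eq:local}.
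\end{proof}

\section{Computation of a boundary invariant}\label{sec:boundary}

\subsection{}
Let $f=\Delta E_6$ be the normalized cusp form of weight $18$ and level one, with unitary Satake parameters $\alpha_\ell^{\pm1}$. Let $W$ be the cuspidal part of the first $p$-adic cohomology of the moduli stack of elliptic curves over $\Qb$, with coefficients in $(\Sym^{16}H^1)(9)$. This is the two-dimensional Galois representation of $f$, twisted to have weight $-1$. It is unramified outside $p$, it is absolutely irreducible on every open subgroup, and its Hodge--Tate weights differ by $17$. Set
\[ \cH=\varinjlim_FH^1(F,W), \]
where $F$ runs over number fields. The transition maps are injective.

Let $\cA$ be the finite-dimensional space of $\QQ$-valued functions on $\cX_0$ that are invariant under $\SO(V_0)(\QQ)$. In this section we define a homomorphism
\[ b\colon\cZ\longrightarrow\cH\otimes_\QQ\cA \]
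and compute $b(C_1)$.

\subsection{}\label{ss:b}
We use the standard description of the toroidal boundary \cite{AMRT,Pin}. Let $P\subset G$ be the stabilizer of $I_\QQ$. Its Levi subgroup is $\GL(I_\QQ)\times\SO(V_0)$. Its unipotent radical $R$ is an extension of $I\otimes V_0$ by the center $R_0=\bigwedge^2I_\QQ$.

The boundary divisors over the open one-dimensional cusps give a canonical partial compactification $\Sh_{K'}\cup\,\partial_{K'}$. For a cofinal family of groups $K'$, the divisor $\partial_{K'}$ is an abelian scheme of relative dimension $16$ over a disjoint union $S_{K'}$ of open modular curves. Its zero section is well defined up to torsion. The $j$-th cohomology of its fibers is the local system attached to $\bigwedge^j(I\otimes V_0)^\vee$.

Let $C\in\cZ$. Take its closure in the partial compactification and restrict it to $\partial_{K'}$. Then apply the polynomial in $[2]^*$ that projects onto the part of degree $16$ along the fibers. The result is homologically trivial, because $S_{K'}$ is an affine curve and so has no $H^2$. Take its $p$-adic Abel--Jacobi class and apply the natural map of local systems
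\begin{equation}\label{eq:sym}
\textstyle\bigwedge^{16}(I\otimes V_0)^\vee\longrightarrow\Sym^{16}I_\QQ^\vee\otimes\det V_0^\vee .
\end{equation}
We obtain a Galois cohomology class with values in the first cohomology of $S_{K',\Qb}$, with coefficients in the target of \eqref{eq:sym} twisted by $\QQ_p(9)$.

This construction commutes with change of level and with the action of $G(\Af)$. Indeed, the transition maps between partial compactifications are finite and flat, so pullback commutes with closure. On the boundary they are compositions of base changes, isogenies and torsion translations, and torsion translations act trivially on cohomology with $\QQ_p$-coefficients.

In the limit over $K'$, the cohomology of $S_{K'}$ is induced from $P(\Af)$. The part on which $\GL(I\otimes\Af)$ acts through the representation $\pi$ generated by $f$ is the direct summand
\begin{equation}\label{eq:ind}
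W\otimes\operatorname{Ind}_{P(\Af)}^{G(\Af)}\Big(\pi\otimes C^\infty\big(\SO(V_0)(\QQ)\backslash\SO(V_0)(\Af)\big)\Big),
\end{equation}
where the induction is not normalized. We project to this summand and evaluate at $1\in G(\Af)$. The class of $C$ is $K$-invariant and $\pi^{\GL_2(\widehat\ZZ)}$ is a line, so the result is an element $b(C)\in\cH\otimes\cA$.

\begin{lemma}\label{lem:b}
The homomorphism $b$ has the following properties.
\begin{enumerate}
\item There are a number field $F_0$ and a Galois-stable lattice $\cT\subset W\otimes\cA$ such that $b$ is $\Gal(\Qb/F_0)$-equivariant, and $b(C)$ comes from $H^1(F,\cT)$ whenever $C$ is defined over $F\supset F_0$.
\item Let $T$ be an integral Hecke operator at $\ell$ for $V$. Then $b(TC)=T'b(C)$, where $T'$ is the Hecke operator for $V_0$ whose Satake transform at $t$ equals that of $T$ at $t\oplus\operatorname{diag}(\alpha_\ell^{\pm1}\ell^{\pm1/2})$.
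\end{enumerate}
\end{lemma}

\begin{proof}
For (1), compute $b$ at one fixed level $K'$. The Abel--Jacobi map exists with $\ZZ_p$-coefficients. The projectors used in \ref{ss:b} do not depend on $C$, so their denominators and fields of definition are fixed.

For (2), the Iwasawa decomposition shows that evaluation at $1$ in \eqref{eq:ind} transforms $T$ into its constant term along $P$. A rational scalar $a$ acts on $\Sym^{16}I_\QQ^\vee$ by $a^{-16}=|a|_{\Af}^{16}$, so $\pi$ is the twist of a unitary representation by $|\det|^8$. The modulus character of $P$ is $|\det|^{17}$. In normalized induction the twist is therefore $|\det|^{8-17/2}=|\det|^{-1/2}$, which gives the stated parameter.
\end{proof}

\subsection{}
Let $Q\in\Sym^2I^\vee$ be the norm form of $\cO$. Then $Q^8$ is an algebraic class in $\Sym^{16}H^1$ of the elliptic curve $\CC/\cO$. Let $\kappa\in\cH$ be the projection to $W$ of the Abel--Jacobi class of $Q^8$, placed at the point $j=0$. This is the class of the Heegner cycle of discriminant $-3$ for $f$.

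\begin{lemma}\label{lem:heegner}
We have $\kappa\neq0$.
\end{lemma}

\begin{proof}
The prime $p=13$ splits in $E$, so the curve $A$ with $j(A)=0$ has ordinary reduction. We use the computation of the $p$-adic Abel--Jacobi map in \cite[\S\S3.7--3.8]{BDP}, after pulling back to the auxiliary level $\Gamma_1(7)$.

Let $G_8$ be the middle component of the Coleman primitive of $f$ with respect to the unit root splitting. The Bloch--Kato logarithm of $\kappa$, evaluated on $f$, is a nonzero multiple of $G_8(A)$. Moreover, the $p$-depletion of $G_8$ is the $p$-adic modular form $8!\,g$, where
\[ g=\sum_{p\nmid n}n^{-9}a_n(f)q^n. \]
The value of this $p$-depletion at $A$ is a linear combination of the values of $G_8$ at $A$ and at its quotients by the canonical subgroups of order $p$ and $p^2$. These quotients are isomorphic to $A$, because $\cO$ has class number one, and $G_8$ has level one. So $\kappa=0$ would imply $g(A)=0$.

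Let $\theta=q\,d/dq$. Since $-9\equiv3\pmod{12}$, we have $g\equiv\theta^3f\pmod{13}$. By the $q$-expansion principle, the same congruence holds between the values at $A$, equipped with a trivialization of its formal group. Ramanujan's formulas for the derivatives of $E_2,E_4,E_6$ give
\[ \theta f=\tfrac12\Delta\,(3E_2E_6-E_4^2),\qquad
\theta^2f=\Delta\big(\tfrac{19}8E_2^2E_6-\tfrac{19}{12}E_2E_4^2+\tfrac5{24}E_4E_6\big). \]
Modulo the ideal $(E_2,E_4)$ we get $\theta^3f\equiv-\frac5{72}\Delta E_6^2\equiv120\,\Delta^2$. The $p$-adic modular forms $E_2$ and $E_4$ vanish at $A$, because $A$ has an automorphism of order $3$. Hence $g(A)\equiv120\,\Delta(A)^2\pmod{13}$, which is a unit.
\end{proof}

\begin{proposition}\label{prop:bC1}
Up to a nonzero constant we have $b(C_1)=\kappa\otimes\Theta$, where
\begin{equation}\label{eq:theta}
\Theta(x)=\sum_{\gamma\in H_0(\QQ)\backslash \Or(V_0)}\det(\gamma)\,\Phi(\gamma x).
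\end{equation}
Here $\Phi$ is an $H_0(\Af)$-invariant function on $\cX_0$ with $\Phi(L_0,w)\ne0$. It is supported on pairs $(L',w')$ such that $L'$ is $\zeta$-stable and $\zeta$ acts on $w'$ by $\nu$.
\end{proposition}

\begin{proof}
The cusps of $\BB$ are the isotropic $E$-lines in $V$, and $H^1(\QQ)$ permutes them transitively. So the terms of \eqref{eq:Z} whose closures meet the boundary over the cusp $I$ are represented by the $\gamma$ that stabilize $I_\QQ$, taken modulo $(P\cap H^1)(\QQ)$.

The unipotent radical $R_H$ of $P\cap H^1$ contains $R_0$, and $R_H/R_0=(I\otimes V_0)^\zeta$. The Levi subgroup of $P\cap H^1$ is
\[ J=\{(a,h)\in E^*\times H_0:(a/\bar a)\det\nolimits_Eh=1\}. \]
Since $\BB$ is invariant under $R_0$, its closure is transversal to the boundary. It meets the boundary in the fiber over a point $\tau_0$ with $j=0$, along the subtorus with tangent space $(I\otimes V_0)^\zeta\otimes\RR$.

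The cohomology class of this subtorus is a multiple of a generator $v$ of the top exterior power of the annihilator of $(I\otimes V_0)^\zeta$. Over $\CC$ this annihilator is $(e_+\otimes V^\vee_{0,+})\oplus(e_-\otimes V^\vee_{0,-})$, where the subscripts denote eigenvectors and eigenspaces of $\zeta$, and $e_+e_-=Q$. Therefore \eqref{eq:sym} sends $v$ to a nonzero multiple of $Q^8\otimes\det$.

Write $\gamma=um$ with $u\in R(\QQ)$ and $m=(a,\gamma_0)\in\GL(I_\QQ)\times \Or(V_0)$. For fixed $m$ and $x\in\cX$, varying $u$ in $R_H(\QQ)\backslash R(\QQ)$ gives parallel subtori of the fiber over $a^{-1}\tau_0$, with multiplicities $\varphi_1(umx)$. The quotient $R_H\backslash R$ is a vector group, so the total class of these subtori is given by their average density. For a suitable Haar measure it is
\[ \varphi_R(mx)\,m^*v,\qquad\text{where}\quad\varphi_R(x)=\int_{(R_H\backslash R)(\Af)}\varphi_1(ux)\,du . \]

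To compute $b$ we only need the points $x=(I\oplus L'\oplus I^\vee,w')$ with $(L',w')\in\cX_0$. In this way we regard $\cX_0$ as a subset of $\cX$. Suppose that $\varphi_R(mx)\ne0$. Passing to the graded pieces for the flag $I_\QQ\subset I_\QQ^\perp$, we see that $aI$ and $\gamma_0L'$ are $\zeta$-stable, and that $\zeta$ acts on $\gamma_0w'$ by $\nu$. As $\cO$ is principal, $a\in E^*\GL(I)$. So only the point $j=0$ of the modular curve occurs.

The terms lying over $\tau_0$ are those with $a\in E^*$. For them $a^*Q^8=\Nm(a)^8Q^8$, while $\gamma_0$ acts on $\det V_0^\vee$ by its determinant. By Hilbert's Theorem 90 the map $J\to H_0$ is surjective on rational and on adelic points, and its kernel is $\mathbb G_m$. This gives \eqref{eq:theta}, with
\[ \Phi(x)=\sum_{a\in\QQ^*\backslash E^*}\Nm(a)^8\,\varphi_R\big((a,1)x\big). \]
The terms are nonnegative, and the one with $a=1$ is positive at $(L_0,w)$. The assertion on the support was proved above.

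Finally, translation by $(a,h)\in J(\Af)$ multiplies $\varphi_R$ by $|\Nm a|^8_{\Af}$. Since $\QQ$ and $E$ have class number one, $\Phi(x)$ is a constant multiple of the sum of $|\Nm a|_{\Af}^{-8}\varphi_R((a,1)x)$ over $a\in\Af^*\backslash(E\otimes\Af)^*/\widehat\cO^*$. This sum is invariant under $H_0(\Af)$.
\end{proof}

\section{The image of the boundary invariant}\label{sec:infinite}

\subsection{}
The goal of this section is the following statement.

\begin{theorem}\label{thm:infinite}
There is a constant $N_0$ such that, for every prime $N\ge N_0$ with $N\equiv1\pmod3$ and for a suitable choice of $w$, the classes $b(C_\ell)$ span a $\QQ$-vector space of infinite dimension.
\end{theorem}

If the span were finite-dimensional, the norm relation would make $b(T_\ell C_1)$ divisible by $\ell-1$ for many primes $\ell$. To rule this out we need an eigencomponent of $\Theta$ on which the eigenvalues of $T_\ell$ can be controlled. The space $\cA\otimes\CC$ is a direct sum of simultaneous Hecke eigenspaces. We write $\Theta=\sum_\sigma\Theta_\sigma$ accordingly, and we denote by $t_\ell(\sigma)\in\SO_{16}(\CC)$ the Satake parameter of $\sigma$ at $\ell$.

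\begin{lemma}\label{lem:separation}
For $N$ large and suitable $w$, there is a $\sigma$ with $\Theta_\sigma\ne0$ such that the $16$ eigenvalues of $t_7(\sigma)$ are distinct and have the form
\begin{equation}\label{eq:pairs}
7^{\pm1/2}s_i^{\pm1},\qquad s_1,\dots,s_4\in\CC^*.
\end{equation}
\end{lemma}

\begin{proof}
Over $\QQ_7$, the quotient $H_0\backslash\SO(V_0)$ is the affine symmetric variety $\GL_8\backslash\SO_{16}$. It has rank $4$, and the stabilizer of its open Borel orbit has Levi subgroup $\GL_2^4$. We apply \cite[Theorem 1.2.1]{Sak}. It says that the spherical Hecke algebra acts on the compactly supported spherical functions on this variety through restriction to the parameters \eqref{eq:pairs}, and that these functions form a torsion-free module over the resulting quotient.

Let $\delta_0$ be the characteristic function of the set of $\zeta$-stable self-dual lattices in $V_0\otimes\QQ_7$. This set is a single $H_0(\QQ_7)$-orbit. So a Hecke operator kills $\delta_0$ if and only if its Satake transform vanishes on all the parameters \eqref{eq:pairs}.

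By Proposition \ref{prop:bC1}, $\Phi$ is the product of $\delta_0$ and a function of the components away from $7$. An operator that kills $\delta_0$ therefore kills $\Theta$. Hence $t_7(\sigma)$ has the form \eqref{eq:pairs} whenever $\Theta_\sigma\ne0$. Let $T$ be the operator at $7$ whose Satake transform is the discriminant of the characteristic polynomial. It remains to arrange that $T\Theta\ne0$.

The discriminant does not vanish identically on \eqref{eq:pairs}, so $(T\delta_0)(L_1)\ne0$ for some lattice $L_1$. The value of $T\xi$ at $L_1$ depends only on the restriction of $\xi$ to a finite set $\Sigma$ of lattices, independent of $N$. We view these as lattices in $V_0$ that agree with $L_0$ away from $7$.

Let $\Xi$ be the finite set of isometries $\zeta'\ne\zeta$ of $V_0$ that preserve some $L'\in\Sigma$ and satisfy $\zeta'^2+\zeta'+1=0$. No $\zeta'\in\Xi$ agrees with $\zeta$ on a whole eigenspace of $\zeta$ in $V_0\otimes E$, for by conjugation it would agree on both. The same holds modulo $N$ once $N$ is large. If moreover $N>|\Xi|$, the $\nu$-eigenspace of $\zeta$ modulo $N$ is not a union of $|\Xi|$ proper subspaces. We can then choose $w$ in it so that no $\zeta'\in\Xi$ acts on $w$ by $\nu$.

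Let $L'\in\Sigma$. The cosets in \eqref{eq:theta} correspond bijectively to the isometries $\zeta'=\gamma^{-1}\zeta\gamma$. A coset contributes to $\Theta(L',w)$ only if $\zeta'$ preserves $L'$ and acts on $w$ by $\nu$. By the choice of $w$ this forces $\zeta'=\zeta$. Thus $\Theta(L',w)=\Phi(L_0,w)\,\delta_0(L')$ for all $L'\in\Sigma$, and $(T\Theta)(L_1,w)\ne0$.
\end{proof}

From now on $N$, $w$ and $\sigma$ are as in Lemma \ref{lem:separation}. Set
\[ t_\ell=t_\ell(\sigma)\oplus\operatorname{diag}(\alpha_\ell^{\pm1}\ell^{\pm1/2}),\qquad e_\ell=\ell^{45}\det(1-t_\ell). \]

\begin{proposition}\label{prop:even}
There are unitary, self-dual, regular algebraic cuspidal representations $\pi_i$ of general linear groups of even rank over $\QQ$, and even integers $d_i>0$, with the following property. For almost all $\ell$, the eigenvalues of $t_\ell$ are the numbers
\begin{equation}\label{eq:string}
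s\ell^{(d_i-1)/2},\ s\ell^{(d_i-3)/2},\ \dots,\ s\ell^{(1-d_i)/2},
\end{equation}
where $i$ varies and $s$ runs over the Satake parameters of $\pi_{i,\ell}$.
\end{proposition}

\begin{proof}
The group $\SO(V_0)$ is compact at infinity and split at every prime. By \cite[Theorem 4.0.1]{Tai}, the eigensystem $\sigma$ has an Arthur parameter $\boxplus_i\pi_i[d_i]$, with the $\pi_i$ unitary, self-dual and cuspidal. The eigenvalues of $t_\ell(\sigma)$ are given by the strings \eqref{eq:string} at every unramified prime. The infinitesimal character $\{\pm7,\dots,\pm1,0,0\}$ is obtained in the same way, additively, from those of the $\pi_i$. We also have the bound \cite[Corollary 2.5]{JS}
\begin{equation}\label{eq:JS}
\ell^{-1/2}<|s|<\ell^{1/2}.
\end{equation}

Suppose that some $d_i$ is odd, and let $s$ be a Satake parameter of $\pi_{i,7}$. Each string at $\ell=7$ is either contained in $s\cdot7^\ZZ$ or disjoint from it. By \eqref{eq:JS}, a string of odd length contained in this set has middle term $s$. The eigenvalues of $t_7(\sigma)$ are distinct, so there is exactly one such string. Hence $s\cdot7^\ZZ$ contains an odd number of eigenvalues, contradicting \eqref{eq:pairs}.

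So all the $d_i$ are even. The entries of the infinitesimal character of $\pi_i$ then lie in $\frac12+\ZZ$, and they are symmetric about $0$, so the rank is even. They are distinct, because a repeated entry would produce two different repeated entries in $\{\pm7,\dots,\pm1,0,0\}$. Thus $\pi_i$ is regular algebraic. To pass from $t_\ell(\sigma)$ to $t_\ell$, add the unitary representation attached to $f$, with $d_i=2$.
\end{proof}

\begin{lemma}\label{lem:primes}
Let $F$ be a Galois number field. There is a sequence of primes $\ell_n\equiv1\pmod{p^n}$, completely split in $F$, such that the numbers $e_{\ell_n}$ are $p$-adic integers of bounded valuation.
\end{lemma}

\begin{proof}
By \cite{CH} and a Tate twist, each $\pi_i$ has a semisimple $p$-adic Galois representation $\rho_i$, Hodge--Tate at $p$, whose Frobenius eigenvalues are the numbers $s\ell^{1/2}$. Let $\chi$ be the cyclotomic character, normalized to take the value $\ell$ on Frobenius. Then
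\[ \rho=\bigoplus_i\ \bigoplus_{j=-d_i/2}^{d_i/2-1}\rho_i\otimes\chi^j \]
has the same Frobenius eigenvalues as $t_\ell$. By Chebotarev's theorem it suffices to find $g\in\Gal(\Qb/F)$ with $\chi(g)=1$ such that no $\rho_i(g)$ has the eigenvalue $1$. Indeed, we then have $\det(1-\rho(g))\ne0$, and we can approximate $g$ by Frobenius elements.

Let $\cG$ be the Zariski closure of the image of $\Gal(\Qb/F)$ under $\chi\oplus\bigoplus_i\rho_i$. After enlarging $F$, it is connected and reductive. We view $\chi$ as a character of $\cG$. Let $\cG'$ be the closure of the image of $\Gal(\Qb/F(\mu_{p^\infty}))$. Then $\cG/\cG'$ is a torus. Each of its characters gives a Hodge--Tate character of $\Gal(F(\mu_{p^\infty})/F)$, which agrees with an integral power of $\chi$ on an open subgroup. As $\cG$ is connected, it follows that $\cG'=\ker\chi$.

If no $g$ as above exists, every element of $\ker\chi$ has the eigenvalue $1$ on $\bigoplus\rho_i$. So for a maximal torus $\mathbb T$ of $\cG$, some weight of $\bigoplus\rho_i$ is trivial on the identity component of $\mathbb T\cap\ker\chi$. This weight is a rational multiple of $\chi$. The Hodge--Tate cocharacter takes values in $\cG$ \cite{Ser}, so it is conjugate to a cocharacter of $\mathbb T$, and it pairs with $\chi$ to $\pm1$. Hence our weight is $\chi^k$ with $k\in\ZZ$.

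It follows that at every unramified prime $\ell$ that splits completely in $F$, some $\rho_i$ has the Frobenius eigenvalue $\ell^k$. But by \eqref{eq:JS} these eigenvalues have absolute value strictly between $1$ and $\ell$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:infinite}]
Choose a finite extension $k/\QQ_p$ and a linear form $\cA\to k$ that is a Hecke eigenvector with the eigenvalues of $\sigma$ and is nonzero on $\Theta$. Composing it with $b$ gives a map $c\colon\cZ\to\cH\otimes_{\QQ_p}k$. Let $\cT_k\subset W\otimes k$ be a stable $\cO_k$-lattice containing the image of $\cT$.

By Lemma \ref{lem:heegner} and Proposition \ref{prop:bC1} we have $c(C_1)\neq0$. By Lemma \ref{lem:b} and \eqref{eq:satake} we have $c(T_\ell C_1)=e_\ell\,c(C_1)$.

Suppose that the $c(C_\ell)$ span a finite-dimensional $\QQ$-vector space. Then they all lie in $H^1(F,W\otimes k)$ for a single Galois number field $F\supset EF_0$. Let $\ell\ne p,N$ split completely in $F$, and put $F_\ell=FE_\ell$. This extension of $F$ has degree $(\ell-1)/3$ and is totally ramified above $\ell$. Since $c(C_\ell)$ is invariant under $\Gal(F_\ell/F)$, Proposition \ref{prop:norm} gives
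\begin{equation}\label{eq:div}
e_\ell\,c(C_1)=(\ell-1)\,c(C_\ell).
\end{equation}

Represent $c(C_1)$ by $y\in H^1(F,\cT_k)$ and $c(C_\ell)$ by $y_\ell\in H^1(F_\ell,\cT_k)$. The representation $W$ has no invariants over any number field. So the torsion subgroup of $H^1(F_\ell,\cT_k)$ is the finite group $H^0(F_\ell,(W\otimes k)/\cT_k)$. This equals $H^0(F,(W\otimes k)/\cT_k)$, because $W$ is unramified at $\ell$ and $F_\ell/F$ is totally ramified there. It is therefore killed by a power $p^a$ that does not depend on $\ell$.

The class $p^ay_\ell$ is then invariant under $\Gal(F_\ell/F)$. By inflation and restriction it comes from a class $z_\ell\in H^1(F,\cT_k)$, and \eqref{eq:div} yields
\[ p^{2a}e_\ell\,y=(\ell-1)\,p^az_\ell\quad\text{in }H^1(F,\cT_k). \]
Now let $\ell$ run through the primes of Lemma \ref{lem:primes}. We find that a fixed nonzero multiple of $y$ is divisible by every power of $p$. Since $H^1(F,\cT_k)=\varprojlim_nH^1(F,\cT_k/p^n)$ \cite[\S2]{Tat}, the class $y$ is torsion. This contradicts $c(C_1)\ne0$.
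\end{proof}

\section{The Griffiths group of $M_d$}\label{sec:Md}

\subsection{}
We now transport the cycles $C_\ell$ to the moduli space of K3 surfaces.

\begin{theorem}\label{thm:main}
Let $N\ge N_0$ be a prime with $N\equiv1\pmod3$, and let $d=2Nm$ with $m>10N$. Then the homologically trivial cycles defined over $\Qb$ span a subspace of infinite dimension in $\Griff^{10}(M_d)$.
\end{theorem}

\subsection{}\label{ss:embed}
Let $L_w\subset L$ be the sublattice of vectors that are orthogonal to $w$ modulo $N$. It is isomorphic to $U(N)\oplus U\oplus E_8(-1)^{\oplus2}$, where $U$ is the hyperbolic plane. So it is the orthogonal complement of a primitive copy of $U(N)$ in the K3 lattice $\Lambda$. Let $u_1,u_2$ be an isotropic basis of this copy, with $(u_1,u_2)=N$.

The vector $u_1+mu_2$ is primitive of square $d$. Let $\Lambda_d$ be its orthogonal complement. Then $M_d=\Gamma_d\backslash D_d$, where $D_d$ is a component of the period domain of $\Lambda_d$, and $\Gamma_d$ is the group of isometries that preserve $D_d$ and act trivially on $\Lambda_d^\vee/\Lambda_d$. Set
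\[ y=\frac{u_1-mu_2}{2m},\qquad (y,y)=-\frac N{2m}. \]
The projection of $\Lambda_d$ to $U(N)\otimes\QQ$ is generated by $(u_1-mu_2)/N$. Hence $y\in\Lambda_d^\vee$ and $\Gamma_dy\subset y+\Lambda_d$. The orthogonal complement of $y$ in $\Lambda_d$ is $L_w$, so the hyperplane $y^\perp\subset D_d$ is a component of $D$.

The stabilizer of $y$ in $\Gamma_d$ extends to $\Lambda$, where it fixes $U(N)$. It thus acts trivially on $L_w^\vee/L_w$, and so it preserves $(L,w)$. For $C\in\cZ$, we restrict $C$ to $y^\perp\times\{(L,w)\}$ and translate it to all the hyperplanes $y'^\perp$ with $y'\in\Gamma_dy$. The sum is a $\Gamma_d$-invariant cycle on $D_d$. It defines a cycle of codimension $10$ on $M_{d,\Qb}$.

We will use the following observation. If $y',y''\in\Gamma_dy$ lie in a negative semidefinite subspace, then $(y'-y'')^2$ is an even integer of absolute value at most $4|(y,y)|<2$. Hence
\begin{equation}\label{eq:gap}
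(y'-y'')^2=0.
\end{equation}
In particular the hyperplanes $y'^\perp\subset D_d$ are pairwise disjoint.

\subsection{}
Let $\Gamma'\subset\Gamma_d$ be the neat normal subgroup of the elements $g$ with $(g-1)\Lambda_d^\vee\subset3\Lambda_d$. Let $X=\Gamma'\backslash D_d$, and let $Y\subset X$ be the smooth divisor defined by the hyperplanes $y'^\perp$.

Choose a smooth projective toroidal compactification $\overline X$ with simple normal crossing boundary, such that at each zero-dimensional cusp the hyperplanes through the cusp are unions of cones. The closure $\overline Y$ of $Y$ is then smooth and transversal to the boundary. Indeed, by \eqref{eq:gap} two branches can approach the same boundary stratum only if they are parallel translates of each other, and then their closures are disjoint.

Let $\partial_k$ be the boundary divisors that dominate one-dimensional cusps. All the other boundary divisors of $\overline X$ are toric. So are the intersections of two boundary divisors, and the boundary divisors of $\overline Y$ over zero-dimensional cusps. None of these toric varieties carries a nonzero holomorphic form of positive degree.

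\begin{proposition}\label{prop:gysin}
Let $\eta$ be a holomorphic $17$-form on $\overline Y$. If its Gysin image in $H^{19}(\overline X,\CC)$ is a sum of Gysin images of classes on the boundary divisors, then $\eta=0$.
\end{proposition}

\begin{proof}
Let $i$ and $j_k$ be the inclusions of $\overline Y$ and $\partial_k$. Taking components of type $(18,1)$, we get $i_*\eta+\sum_kj_{k*}\xi_k=0$, where $\xi_k$ is a holomorphic $17$-form on $\partial_k$. Write $|\eta|^2=\sqrt{-1}\,\eta\wedge\bar\eta$, and similarly for $\xi_k$. Pairing the relation with $i_*\bar\eta$ and with $\sum_kj_{k*}\bar\xi_k$ gives
\begin{equation}\label{eq:a}
a:=-\int_{\overline Y}[\overline Y]\,|\eta|^2=\sqrt{-1}\sum_k\int_{\overline Y\cap\partial_k}\xi_k\wedge\bar\eta=-\sum_k\int_{\partial_k}[\partial_k]\,|\xi_k|^2 .
\end{equation}

Let $\lambda$ be the canonical extension of the Hodge line bundle. The local equation $(y',\omega)$ identifies the normal bundle of $\overline Y$ with $\lambda^{-1}$, away from the zero-dimensional cusps. Toric divisors do not contribute to the integral, so $a=\int_{\overline Y}c_1(\lambda)|\eta|^2$. As $\lambda$ is big on each component of $\overline Y$, we have $a>0$ unless $\eta=0$.

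We next bound the restriction of $\eta$ to the boundary. The Gritsenko lift \cite{Gri} of the product of $\Delta$ with the Jacobi theta series of $E_8^{\oplus2}$ is a nonzero cusp form of weight $20$ for $\Or^+(L)$. At a one-dimensional cusp, the center of the unipotent radical in $\Gamma'$ is generated by the cube of the generator for $\Gamma_d$. If the cusp is orthogonal to $y$, the latter generator fixes $y$, so it preserves $L$. The cusp form therefore vanishes to order at least $3$ along the corresponding boundary divisors of $\overline Y$. Translating it to every component of $\overline Y$, we find that $20\lambda-3\sum_k\partial_k$ is effective on $\overline Y$. Hence
\begin{equation}\label{eq:eta}
\sum_k\int_{\overline Y\cap\partial_k}|\eta|^2\le\frac{20}3\,a .
\end{equation}

Now consider a divisor $\partial_k$, attached to a primitive isotropic sublattice $I'\subset\Lambda_d$ of rank two. Its fiber over a point $\tau$ of the modular curve is an abelian variety with tangent space $(I'^\perp/I')\otimes\CC$. Fourier--Jacobi coefficients of index $\frac13$ are sections of the conormal bundle of $\partial_k$. So the restriction of $-\partial_k$ to this fiber has Hermitian form $-(z,\bar z)/(3\operatorname{Im}\tau)$.

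By \eqref{eq:gap}, the vectors of $\Gamma_dy$ orthogonal to $I'$, if there are any, lie in a single coset $y'+I'$. So $\overline Y$ cuts out on the fiber a divisor contained in a translate of the reduced divisor $\{(y',z)\in\ZZ+\ZZ\tau\}$. The Hermitian form of the latter is
\[ \frac{|(y',z)|^2}{\operatorname{Im}\tau}\le\frac N{2m}\cdot\frac{-(z,\bar z)}{\operatorname{Im}\tau}. \]
For every rational $\varepsilon>3N/2m$, the class $-\varepsilon\partial_k-\overline Y$ is thus ample on the general fiber of $\partial_k$. It is then the sum of an effective $\QQ$-divisor and a vertical one.

The form $\xi_k$ vanishes on every vertical divisor. Indeed, the components of the singular fibers are toric. On a smooth fiber, $\xi_k$ restricts to a monodromy-invariant class in the summand $\Sym^{17}$ of $H^{17}$, and this summand has no invariants. It follows that $\int_{\partial_k}(-\varepsilon[\partial_k]-[\overline Y])\,|\xi_k|^2\ge0$. Summing over $k$ and using \eqref{eq:a}, we obtain
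\begin{equation}\label{eq:xi}
\sum_k\int_{\overline Y\cap\partial_k}|\xi_k|^2\le\frac{3N}{2m}\,a .
\end{equation}

Apply the Cauchy--Schwarz inequality to the middle term of \eqref{eq:a}. By \eqref{eq:eta} and \eqref{eq:xi} we get $a^2\le(10N/m)\,a^2$. Since $m>10N$, this forces $a=0$, and so $\eta=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $B$ be the disjoint union of $\overline Y$ and of all the boundary divisors of $\overline X$, and let $u\colon B\to\overline X$ be the natural map. All of these are defined over $\Qb$. By \ref{ss:embed}, a cycle $C\in\cZ\otimes\QQ$ gives a cycle on $Y$, whose closure in $\overline Y$ we denote by $\overline C$.

The group $\Or(V)$ acts transitively on the components of $D\times\cX$. So for $K'$ small, each component of $\Sh_{K'}$ covers a component of $Y$, compatibly with the cycles $C$. Restricting to the boundary and projecting as in \ref{ss:b}, we obtain a map
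\[ \beta\colon H^{17}(B,\QQ_p(9))\longrightarrow H^{17}(\overline Y,\QQ_p(9))\longrightarrow W\otimes\cA . \]
It is Galois-equivariant over some number field, and it comes from a morphism of rational Hodge structures. If $\overline C$ is homologically trivial on $\overline Y$, then $b(C)=\beta_*\AJ(\overline C)$, by the functoriality of the Abel--Jacobi map.

Before the Tate twist, the target of $\beta$ has only the Hodge types $(17,0)$ and $(0,17)$. By Proposition \ref{prop:gysin}, a class of one of these types in $\ker u_*$ has zero component on $\overline Y$. Hence $\beta$ vanishes on $\ker u_*$.

The image of $u_*$ is a Hodge substructure of $H^{19}(\overline X)$. Its orthogonal complement for the polarization defined by an ample class is a complementary subspace, and it is Galois-stable over a number field. We can therefore write $\beta=\beta'u_*$, where
\[ \beta'\colon H^{19}(\overline X,\QQ_p(10))\longrightarrow W\otimes\cA \]
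is Galois-equivariant over a number field.

The map $\beta'_*\AJ$ kills algebraically trivial cycles. Indeed, the Abel--Jacobi class of such a cycle comes from the Tate module of a Jacobian. This module has no nonzero equivariant map to $W$, since the Hodge--Tate weights of $W$ differ by $17$.

Let $\cZ_0\subset\cZ\otimes\QQ$ be the subspace of cycles that become algebraically trivial on $M_d$. It makes no difference whether we test this over $\CC$ or over $\Qb$. Let $\mathscr R$ be the space of pairs $(C,C')$, where $C\in\cZ_0$ and $C'$ is a cycle over $\Qb$ on the boundary divisors, such that $u_*(\overline C+C')$ is algebraically trivial on $\overline X$. By the localization sequence, $\mathscr R$ maps onto $\cZ_0$.

The pairs for which $\overline C+C'$ is homologically trivial on $B$ form a subspace of finite codimension in $\mathscr R$. For such a pair we have
\[ b(C)=\beta_*\AJ(\overline C+C')=\beta'_*\AJ\big(u_*(\overline C+C')\big)=0. \]
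So $b(\cZ_0)$ is finite-dimensional over $\QQ$. By Theorem \ref{thm:infinite}, the cycles $C_\ell$ then span a space of infinite dimension modulo algebraic equivalence on $M_d$. Since $H^{20}(M_d,\QQ)$ is finite-dimensional, the same is true of their homologically trivial combinations.
\end{proof}

\begin{corollary}\label{cor:main}
For $d$ in a set of density one among the positive even integers, the algebra $\CH^*(\cM_{d,\Qb})$ is not finitely generated. Its tautological subring has infinite codimension, even modulo algebraic equivalence.
\end{corollary}

\begin{proof}
For each prime $N\ge N_0$ with $N\equiv1\pmod3$, Theorem \ref{thm:main} applies to all but finitely many even multiples of $N$. The sum of the reciprocals of these primes diverges, so the degrees to which it applies have density one.

The Chow ring is graded and vanishes above degree $19$. If it were finitely generated it would be finite-dimensional, which Theorem \ref{thm:main} excludes. The tautological subring is finite-dimensional by \cite{PY,BR}, and the last assertion follows.
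\end{proof}

\begin{thebibliography}{BLMM17}
\bibitem[AMRT10]{AMRT} A. Ash, D. Mumford, M. Rapoport and Y.-S. Tai, \emph{Smooth compactifications of locally symmetric varieties}, 2nd ed., Cambridge Univ. Press, 2010.
\bibitem[Art13]{Art} J. Arthur, \emph{The endoscopic classification of representations: orthogonal and symplectic groups}, AMS Colloq. Publ. 61, 2013.
\bibitem[BDP13]{BDP} M. Bertolini, H. Darmon and K. Prasanna, \emph{Generalized Heegner cycles and $p$-adic Rankin $L$-series}, Duke Math. J. 162 (2013).
\bibitem[Bes95]{Bes} A. Besser, \emph{CM cycles over Shimura curves}, J. Algebraic Geom. 4 (1995).
\bibitem[BL19]{BL} N. Bergeron and Z. Li, \emph{Tautological classes on moduli spaces of hyper-K\"ahler manifolds}, Duke Math. J. 168 (2019).
\bibitem[BLMM17]{BLMM} N. Bergeron, Z. Li, J. Millson and C. Moeglin, \emph{The Noether--Lefschetz conjecture and generalizations}, Invent. Math. 208 (2017).
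\bibitem[BR15]{BR} J. H. Bruinier and M. Westerholt-Raum, \emph{Kudla's modularity conjecture and formal Fourier--Jacobi series}, Forum Math. Pi 3 (2015).
\bibitem[Bru02]{Bru} J. H. Bruinier, \emph{On the rank of Picard groups of modular varieties attached to orthogonal groups}, Compositio Math. 133 (2002).
\bibitem[CH13]{CH} G. Chenevier and M. Harris, \emph{Construction of automorphic Galois representations, II}, Camb. J. Math. 1 (2013).
\bibitem[COP23]{COP} S. Canning, D. Oprea and R. Pandharipande, \emph{The Chow ring of the moduli space of degree $2$ quasi-polarized K3 surfaces}, preprint, 2023.
\bibitem[Cor18]{Cor} C. Cornut, \emph{An Euler system of Heegner type}, preprint, 2018.
\bibitem[Del79]{Del} P. Deligne, \emph{Vari\'et\'es de Shimura: interpr\'etation modulaire, et techniques de construction de mod\`eles canoniques}, Proc. Sympos. Pure Math. 33, Part 2, 1979.
\bibitem[DFV23]{DFV} A. Di Lorenzo, R. Fringuelli and A. Vistoli, \emph{Integral Picard group of moduli of polarized K3 surfaces}, arXiv:2305.07574.
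\bibitem[GHS07]{GHS} V. Gritsenko, K. Hulek and G. K. Sankaran, \emph{The Kodaira dimension of the moduli of K3 surfaces}, Invent. Math. 169 (2007).
\bibitem[Gri95]{Gri} V. Gritsenko, \emph{Modular forms and moduli spaces of abelian and K3 surfaces}, St. Petersburg Math. J. 6 (1995).
\bibitem[JS81]{JS} H. Jacquet and J. Shalika, \emph{On Euler products and the classification of automorphic representations I}, Amer. J. Math. 103 (1981).
\bibitem[KN23]{KN} D. Kriz and A. C. Nordentoft, \emph{Horizontal $p$-adic $L$-functions}, preprint, 2023.
\bibitem[Lil21]{Lil} D. T.-B. G. Lilienfeldt, \emph{Heegner cycles in Griffiths groups of Kuga--Sato varieties}, arXiv:2107.06731.
\bibitem[Pin90]{Pin} R. Pink, \emph{Arithmetical compactification of mixed Shimura varieties}, Bonner Math. Schriften 209, 1990.
\bibitem[PY20]{PY} R. Pandharipande and Q. Yin, \emph{Relations in the tautological ring of the moduli space of K3 surfaces}, J. Eur. Math. Soc. 22 (2020).
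\bibitem[Sak08]{Sak} Y. Sakellaridis, \emph{On the unramified spectrum of spherical varieties over $p$-adic fields}, Compos. Math. 144 (2008).
\bibitem[Sch86]{Sch} C. Schoen, \emph{Complex multiplication cycles on elliptic modular threefolds}, Duke Math. J. 53 (1986).
\bibitem[Ser79]{Ser} J.-P. Serre, \emph{Groupes alg\'ebriques associ\'es aux modules de Hodge--Tate}, Ast\'erisque 65 (1979).
\bibitem[Ta\"i19]{Tai} O. Ta\"ibi, \emph{Arthur's multiplicity formula for certain inner forms of special orthogonal and symplectic groups}, J. Eur. Math. Soc. 21 (2019).
\bibitem[Tat76]{Tat} J. Tate, \emph{Relations between $K_2$ and Galois cohomology}, Invent. Math. 36 (1976).
\bibitem[Vis89]{Vis} A. Vistoli, \emph{Intersection theory on algebraic stacks and on their moduli spaces}, Invent. Math. 97 (1989).
\bibitem[Zha21]{Zha} R. Zhao, \emph{Special cycles on orthogonal Shimura varieties}, arXiv:2111.07475.
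\end{thebibliography}
\end{document}
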